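\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}

\title[The Hardy--Littlewood conjecture for large exponents]{A constrained optimization problem for exponential sums: The Hardy--Littlewood conjecture for large exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Which sum of $N$ distinct exponentials with coefficients in the unit disc has the largest $L^q$ norm? The Dirichlet kernel does when $q$ is an even integer, and a conjecture going back to Hardy and Littlewood gives the same answer for every $q>2$. We prove the conjecture, with a stability estimate, for all $q$ above a threshold independent of $N$, and for all $q\ge4$ within a fixed distance of an even integer.
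\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Equip the unit circle $\T$ with normalized Lebesgue measure, let $D_N(z)=1+z+\cdots+z^{N-1}$, and consider sums
\begin{equation}\label{sum}
f(z)=\sum_{j=1}^N a_jz^{n_j},\qquad n_1<\cdots<n_N,\quad n_j\in\Z,\quad |a_j|\le1 .
\end{equation}
The rearrangement theorems of Hardy, Littlewood and Gabriel \cite{HLP} show that
\begin{equation}\label{HL}
\|f\|_q\le\|D_N\|_q
\end{equation}
when $q$ is an even integer. The Hardy--Littlewood conjecture asserts that (\ref{HL}) holds for every real $q\ge2$, and that the reverse inequality holds for $q\le2$ when all $|a_j|=1$. See \cite[\S2.2]{klemes} for its history.

The reverse inequality at $q=1$ is the strong Littlewood conjecture. In 2026, Alsalem \cite{alsalem} proved it for $a_j=1$ and large $N$, and G\'omez-Serrano, Ortega-Cerd\`a and Tamura \cite{GOT} proved it for consecutive frequencies. On the side $q>2$, we know of no exponent other than the even integers for which (\ref{HL}) has been established for all $N$.

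The corresponding problem on $\R^d$ is to find the best constant in $\|\widehat g\|_q\le{\bf B}_{q,d}|E|^{1/q'}$ for $|g|\le1_E$. Christ \cite{christ} showed that ellipsoids are the maximizers among indicator functions when $q$ is close to an even integer $m\ge4$. Maldague \cite{maldague} extended this to all $|g|\le1_E$ and proved a stability estimate. Both arguments use a Taylor expansion about the ball, and neither gives control on how close $q$ must be to $m$.

We need some notation to state the main theorem. Let $\mathcal P_N$ be the set of sums (\ref{sum}) with all $|a_j|=1$. Let $\mathfrak D_N\subset\mathcal P_N$ consist of the functions $\sigma z^nD_N(\omega z^d)$ with $|\sigma|=|\omega|=1$, $n\in\Z$ and $d\ge1$. Define
\[
\delta(f):=\|D_N\|_4^4-\|f\|_4^4 .
\]
When all $a_j=1$, this is the amount by which the additive energy of $\{n_j\}$ falls short of that of an arithmetic progression.

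\begin{theorem}\label{main}
There is an absolute constant $c_0\in(0,\frac14]$ such that the following holds for every $N\ge1$ and every $q\ge4$ with
\begin{equation}\label{range}
\operatorname{dist}(q,2\Z)\le c_0q,
\end{equation}
and in particular for every $q\ge1/c_0$. Every sum (\ref{sum}) satisfies $\|f\|_q\le\|D_N\|_q$, with equality if and only if $f\in\mathfrak D_N$. Moreover, every $f\in\mathcal P_N$ satisfies
\begin{equation}\label{stab}
\|f\|_q^q\le\Big(1-c_0\frac{\delta(f)}{N^3}\Big)\|D_N\|_q^q .
\end{equation}
\end{theorem}

The linear dependence on $\delta(f)$ is optimal; see \S\ref{opt}. The theorem is not the whole conjecture. It says nothing about $2<q<4$, and it omits a bounded set of exponents above $4$. The constant $c_0$ is effective, but the value given by the proof is very small.

Since $c_0$ does not depend on $N$, the theorem passes to the line.

\begin{corollary}\label{line}
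Let $q\ge4$ satisfy (\ref{range}), let $I=[0,1]$, and let $|g|\le1_E$, where $E\subset\R$ has measure $1$. Then
\[
\|\widehat g\|_q^q\le\Big(1-c_0\big(\|\widehat{1_I}\|_4^4-\|\widehat g\|_4^4\big)\Big)\|\widehat{1_I}\|_q^q .
\]
\end{corollary}

Thus the stability estimate of \cite[Theorem 1.1]{maldague} for $d=1$, $q=4$ carries over to all these exponents, with a relative constant independent of $q$.

The one outside result used in the proof of Theorem \ref{main} is the following. Let $\mathcal S$ be the set of trigonometric polynomials whose coefficients are nonnegative, even, and nonincreasing in $|m|$.

\begin{theorem}[{\cite[Theorems 374 and 375]{HLP}}]\label{gabriel}
The class $\mathcal S$ is closed under multiplication. Let $R$ be a trigonometric polynomial such that $|\widehat R|$ is even and largest at $0$, and let $R^\#\in\mathcal S$ have as its coefficients the symmetric decreasing rearrangement of $|\widehat R|$. Then $|\int R^k|\le\int(R^\#)^k$ for every integer $k\ge2$.
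\end{theorem}

The idea of leaving the even integers by means of a stability estimate comes from \cite{christ,maldague}. We implement it without locating a progression near $\{n_j\}$ and without a Taylor expansion about $D_N$.

Write $q/2=k+\eta$ with $k$ an integer and $0\le\eta<1$. Then $x^{q/2}$ is a positive combination of $x^k$ and $x^{k+1}$, minus a small convex function $V$. In \S\ref{even} we show that the two integer powers give a relative gain of at least $c\,\delta(f)/N^3$, uniformly in $k$.

The term $V$ requires a \emph{lower} bound for $\int V(|f|^2)$ which is exact when $f=D_N$. This is the main point, and it is supplied in \S\ref{reverse}: $|f|^2$ majorizes a polynomial lying uniformly within $O(\delta(f)/N)$ of $|D_N|^2$. The resulting relative loss is $O(\eta(1-\eta)k^{-1}\delta(f)/N^3)$. Both estimates rest on a decomposition of $\delta(f)$ given in \S\ref{pairs}. They are combined in \S\ref{proof}, and the corollary is proved in \S\ref{real}.

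Below, $c$ and $C$ are positive absolute constants that may change from line to line, and $F:=|D_N|^2$, so that $\widehat F(m)=(N-|m|)_+$. We use the standard bounds
\begin{equation}\label{dirichlet}
n^2\big(1-\tfrac12n^2\theta^2\big)\le|D_n(e^{i\theta})|^2\le\frac{n^2}{1+cn^2\theta^2}\qquad(n\ge2,\ |\theta|\le\pi).
\end{equation}
They imply that
\begin{equation}\label{moments}
cN^{2s-1}s^{-1/2}\le\int F^s\le CN^{2s-1}s^{-1/2}\qquad(N\ge2,\ s\ge1).
\end{equation}
If $N\le2$, then $\mathcal P_N=\mathfrak D_N$. In \S\S\ref{pairs}--\ref{reverse} we therefore fix $N\ge3$ and $f\in\mathcal P_N$.

\section{The deficit $\delta(f)$ as a sum over pairs}\label{pairs}

Let $A=\{n_1,\dots,n_N\}$, set $a(n_j)=a_j$ and $a=0$ off $A$, and write $w_j=a_jz^{n_j}$. For $x\ge1$ let
\[
\nu(x)=\#\{n\in A:n+x\in A\},\qquad r(x)=\widehat{|f|^2}(x)=\sum_na(n+x)\overline{a(n)} .
\]
Then $|r(x)|\le\nu(x)$ and
\begin{equation}\label{mass}
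\sum_{x\ge1}\nu(x)=\binom N2=\sum_{m\ge1}\widehat F(m).
\end{equation}
For a monomial $\Theta=\sigma z^x$ with $|\sigma|=1$ and $x\ge1$, define
\begin{align*}
\kappa(\Theta)&=\operatorname{Re}\int|f|^2\overline\Theta=\operatorname{Re}\,\overline\sigma r(x),\\
\varphi(\Theta)&=\nu(x)-\kappa(\Theta)=\frac12\sum_{n,\,n+x\in A}|a(n+x)-\sigma a(n)|^2 .
\end{align*}
Note that $0\le\varphi(\Theta)\le2\nu(x)$. For $1\le u<v\le N$, put $\Theta_{uv}=w_v\overline{w_u}$ and $\eps(u,v)=N-(v-u)-\kappa(\Theta_{uv})$. Thus
\begin{equation}\label{split}
\eps(u,v)=\big[N-(v-u)-\nu(n_v-n_u)\big]+\varphi(\Theta_{uv}).
\end{equation}

\begin{lemma}\label{local}
Both terms on the right of (\ref{split}) are nonnegative, and
\[
\delta(f)=2\sum_{u<v}\eps(u,v).
\]
If $\delta(f)=0$, then $f\in\mathfrak D_N$.
\end{lemma}

\begin{proof}
Let $x=n_v-n_u$. The integers $n_u,\dots,n_{v-1}$ lie in distinct residue classes modulo $x$. The largest element $n$ of $A$ in each of these classes has $n+x\notin A$. Hence $\nu(x)\le N-(v-u)$, which is the first claim.

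Expanding one factor of $|f|^2$ gives $\|f\|_4^4=N^2+2\sum_{u<v}\kappa(\Theta_{uv})$. For $D_N$, the term indexed by $(u,v)$ equals $N-(v-u)$. This gives the identity.

If $\delta(f)=0$, then $\eps(1,2)=0$. Thus $\nu(n_2-n_1)=N-1$, so $A$ is a progression. Also $\varphi(\Theta_{12})=0$, so $a_{j+1}/a_j$ is constant.
\end{proof}

The next lemma controls products of the monomials $\Theta_{uv}$.

\begin{lemma}\label{product}
Let $\Theta=\Theta_{u_1v_1}\cdots\Theta_{u_Jv_J}=\sigma z^x$ and $m=\sum_i(v_i-u_i)$. Then
\[
\kappa(\Theta)+\nu(x)\ge2(N-m)-\max(2,J)\sum_{i=1}^J\eps(u_i,v_i).
\]
\end{lemma}

\begin{proof}
Let $x_i=n_{v_i}-n_{u_i}$, and let $A'$ be the set of $n\in A$ such that $n+x_1+\cdots+x_i\in A$ for every $i\le J$. At most $N-\nu(x_i)$ points leave $A$ for the first time at step $i$, so $|A'|\ge N-\sum_i(N-\nu(x_i))$. Now
\[
\kappa(\Theta)+\nu(x)=\sum_{n,\,n+x\in A}\Big(2-\frac12|a(n+x)-\sigma a(n)|^2\Big),
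\]
and every term is nonnegative. Keep only the terms with $n\in A'$. For these, telescope $a(n+x)-\sigma a(n)$ along the $J$ steps and apply the Cauchy--Schwarz inequality. This gives
\[
\kappa(\Theta)+\nu(x)\ge2N-2\sum_i\big(N-\nu(x_i)\big)-J\sum_i\varphi(\Theta_{u_iv_i}).
\]
The conclusion follows from (\ref{split}) and Lemma \ref{local}.
\end{proof}

From now on let $M=\lfloor N/2\rfloor$, so that $N/3\le M\le N-2$, and set
\[
\tau:=N^{-3}\sum_{1\le v-u\le M}\eps(u,v).
\]

\begin{corollary}\label{short}
We have $\delta(f)/(18N^3)\le\tau\le1$.
\end{corollary}

\begin{proof}
The upper bound holds because $\delta(f)\le\|D_N\|_4^4\le N^3$. Suppose $v-u>M$, and let $u'=\lfloor(u+v)/2\rfloor$. Then $u'-u$ and $v-u'$ lie in $[1,M]$. Lemma \ref{product} and the bound $\nu(n_v-n_u)\le N-(v-u)$ give
\[
\eps(u,v)\le2\eps(u,u')+2\eps(u',v).
\]
A given pair occurs at most twice as $(u,u')$ and at most twice as $(u',v)$. Hence $\sum_{u<v}\eps(u,v)\le9N^3\tau$.
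\end{proof}

\section{Stability for $q=2k$, uniformly in $k$}\label{even}

\begin{proposition}\label{gain}
For every integer $k\ge2$,
\[
\int F^k-\int|f|^{2k}\ge ck^{-1/2}N^{2k-4}\delta(f).
\]
\end{proposition}

For $G,G'\in\mathcal S$, write $G\preceq G'$ if $\sum_{|m|\le T}\widehat G(m)\le\sum_{|m|\le T}\widehat{G'}(m)$ for all $T\ge0$. Each $K\in\mathcal S$ is a nonnegative combination of the polynomials $K_T=\sum_{|m|\le T}z^m$. Hence
\begin{equation}\label{order}
G\preceq G',\quad K\in\mathcal S\qquad\Longrightarrow\qquad\int GK\le\int G'K .
\end{equation}

Let $\widetilde F\in\mathcal S$ be obtained from $F$ by replacing the coefficients with $M\le|m|\le N-1$ by their mean $(N-M+1)/2$. Then for $T\ge1$,
\[
\Delta(T):=\sum_{m=1}^T\big(\widehat F-\widehat{\widetilde F}\big)(m)=
\begin{cases}\frac12(T+1-M)(N-1-T),&M\le T\le N-2,\\0,&\text{otherwise.}\end{cases}
\]
Since $n=N-M$ is at least $\max(2,N/2)$,
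\begin{equation}\label{Dsum}
\sum_T\Delta(T)=\frac{n^3-n}{12}\ge\frac{N^3}{128}.
\end{equation}
Summation by parts shows that for every even sequence $L$,
\begin{equation}\label{abel}
\sum_{m\in\Z}L(m)\big(\widehat F-\widehat{\widetilde F}\big)(m)=2\sum_T\Delta(T)\big(L(T)-L(T+1)\big).
\end{equation}

The following lemma is a stability form, with complex weights, of the integer case of Pollard's inequality \cite{pollard}.

\begin{lemma}\label{pollard}
Let $F_\tau=(1-\tau)F+\tau\widetilde F$. Then $(|f|^2)^\#\preceq F_\tau\preceq F$.
\end{lemma}

\begin{proof}
The second relation holds because $\Delta\ge0$. Let $r^*(1)\ge r^*(2)\ge\cdots$ list the numbers $|r(x)|$, $x\ge1$. All three polynomials have constant term $N$, so we must show that
\begin{equation}\label{goal}
\sum_{m=1}^Tr^*(m)\le\sum_{m=1}^T\widehat F(m)-\tau\Delta(T)\qquad(T\ge1).
\end{equation}
For $T\ge N-1$ this follows from (\ref{mass}). Let $1\le T\le N-2$, and put $t=N-1-T$ and $\chi(y)=(1-t/y)_+$.

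Fix $x$ with $\nu=\nu(x)\ge1$. Since $|r(x)|\le\nu$, we have $(|r(x)|-t)_+\le\chi(\nu)|r(x)|$. The values of $\kappa(\Theta_{uv})$ over the $\nu$ pairs with $n_v-n_u=x$ sum to $|r(x)|^2$. Therefore
\begin{equation}\label{onex}
(|r(x)|-t)_+\le\chi(\nu)\frac{\nu^2+|r(x)|^2}{2\nu}=\sum_{n_v-n_u=x}\chi(\nu)\Big(1-\frac{\varphi(\Theta_{uv})}{2\nu}\Big).
\end{equation}

Fix one such pair, and write $y=N-(v-u)$ and $\varphi=\varphi(\Theta_{uv})$. Thus $\nu\le y\le N$ and $\eps(u,v)=y-\nu+\varphi$. We claim that
\begin{equation}\label{onepair}
\chi(\nu)\Big(1-\frac\varphi{2\nu}\Big)\le\chi(y)-\gamma\cdot(y-\nu+\varphi),\qquad\gamma:=\frac{\min(t,(y-t)_+)}{2N^2}.
\end{equation}
Both sides vanish if $y\le t$, so let $y>t$. Both sides are affine in $\varphi\in[0,2\nu]$, so it suffices to check the two endpoints. At $\varphi=2\nu$, we have $\gamma\cdot(y+\nu)\le(y-t)/N\le\chi(y)$. At $\varphi=0$, the difference $\chi(y)-\chi(\nu)$ equals $t(y-\nu)/(y\nu)$ if $\nu\ge t$, and equals $(y-t)/y$ if $\nu<t$. In both cases it is at least $\gamma\cdot(y-\nu)$. This proves (\ref{onepair}).

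Suppose that $T\ge M$ and $v-u\le M$. Then $y-t\ge T+1-M$, so
\[
\gamma\ge\frac{\min(N-1-T,\,T+1-M)}{2N^2}\ge\frac{\Delta(T)}{N^3}.
\]
Sum (\ref{onex}) over $x$, and use (\ref{onepair}) and $\eps\ge0$. For every $1\le T\le N-2$ we obtain
\[
\sum_{x\ge1}(|r(x)|-t)_+\le\sum_{u<v}\chi(N-(v-u))-\tau\Delta(T)=\sum_{m=1}^T(N-m-t)-\tau\Delta(T).
\]
Since $\sum_{m=1}^Tr^*(m)\le tT+\sum_x(|r(x)|-t)_+$, this gives (\ref{goal}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{gain}]
By Theorem \ref{gabriel}, Lemma \ref{pollard}, and $k$ applications of (\ref{order}),
\[
\int|f|^{2k}\le\int F_\tau^k .
\]
By Corollary \ref{short}, it is enough to prove that
\begin{equation}\label{Ftau}
\int F^k-\int F_\tau^k\ge c\tau k^{-1/2}N^{2k-1}.
\end{equation}

\emph{Large $k$.} By convexity, the left side of (\ref{Ftau}) is at least $\tau\int(F^k-|\widetilde F|^k)$. Write $z=e^{i\theta}$, and first let $|\theta|\le1/N$. On this arc $\widetilde F\ge0$. By (\ref{abel}), (\ref{Dsum}) and $M\ge N/3$,
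\[
F-\widetilde F=4\sin(\theta/2)\sum_T\Delta(T)\sin\big((T+\tfrac12)\theta\big)\ge cN^4\theta^2 .
\]
So $F^k-\widetilde F^k\ge F^k(1-e^{-ckN^2\theta^2})\ge0$ there. By (\ref{dirichlet}), $F^k\ge\frac12N^{2k}$ when $|\theta|\le1/(N\sqrt k)$. The arc therefore contributes at least $ck^{-1/2}N^{2k-1}$ to $\int(F^k-|\widetilde F|^k)$.

Now let $1/N\le|\theta|\le\pi$. The coefficients of $\widetilde F$ are nonnegative, sum to $N^2$, and are at least $N/4$ for $|m|<N$. By (\ref{dirichlet}),
\[
|\widetilde F|\le N^2-\frac N4\big(2N-1-|D_{2N-1}|\big)\le(1-c)N^2 .
\]
Since $\int\widetilde F^2\le N^3$, the integral of $|\widetilde F|^k$ over this region is at most $(1-c)^{k-2}N^{2k-1}$. Hence (\ref{Ftau}) holds for all $k\ge k_0$, where $k_0$ is an absolute constant.

\emph{Bounded $k$.} Let $2\le k<k_0$ and $L=\widehat{F^{k-1}}$. By (\ref{order}) and (\ref{abel}),
\begin{equation}\label{single}
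\int F^k-\int F_\tau^k\ge\int F^{k-1}(F-F_\tau)=2\tau\sum_T\Delta(T)\big(L(T)-L(T+1)\big).
\end{equation}
We have $F=\sum_{j=0}^{N-1}K_j$. Let $G=\sum_{0\le j\le N/(3k)}K_j$, so that $G$ and $F-G$ belong to $\mathcal S$. Then $F^{k-1}-FG^{k-2}\in\mathcal S$.

The coefficients $g_j$ of $G^{k-2}$ are nonnegative and even, vanish for $|j|>M$, and have sum $G(1)^{k-2}\ge(N/(3k))^{2k-4}$. For $M\le T\le N-2$ it follows that
\begin{align*}
L(T)-L(T+1)&\ge\sum_{|j|\le M}g_j\big(\widehat F(T-j)-\widehat F(T-j+1)\big)\\
&\ge\sum_{j\ge0}g_j\ge\frac12\Big(\frac N{3k}\Big)^{2k-4}.
\end{align*}
Together with (\ref{single}) and (\ref{Dsum}), this proves (\ref{Ftau}) for the remaining $k$.
\end{proof}

\section{A polynomial near $|D_N|^2$ that is majorized by $|f|^2$}\label{reverse}

\begin{proposition}\label{loss}
There is a trigonometric polynomial $H$ with $0\le H\le N^2$ and
\begin{equation}\label{close}
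\|H-F\|_\infty\le1200\,\delta(f)/N,
\end{equation}
such that for every continuous convex function $V$ on $[0,N^2]$,
\begin{equation}\label{major}
\int V(H)\le\int V(|f|^2).
\end{equation}
\end{proposition}

We repeat a block of consecutive terms of $f$ periodically, and use its discrete Fourier expansion to couple $z$ with a second uniformly distributed point of $\T$. The use of Jensen's inequality is in the spirit of the Berezin--Lieb inequalities.

\begin{proof}
\emph{Step 1: the coupling.} Fix integers $1\le b<b'\le N$ and let $\ell=b'-b$. Define monomials $W_j$, $j\in\Z$, by
\[
W_j=w_j\quad(b\le j<b'),\qquad W_{j+\ell}=\Theta_{bb'}W_j .
\]
Then $W_{b'}=w_{b'}$, and the frequencies of the $W_j$ are strictly increasing.

Fix $z\in\T$. The $\ell$ sequences $j\mapsto\zeta^j$ with $\zeta^\ell=\Theta_{bb'}(z)$ form a basis for the sequences $s_j$ satisfying $s_{j+\ell}=\Theta_{bb'}(z)s_j$. This basis is orthonormal with respect to averaging over $b\le j<b'$. Write $W_j(z)=\sum_\zeta c_\zeta\zeta^j$, and let $\pi_z$ be the probability measure with mass $|c_\zeta|^2$ at $\zeta$. Then
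\begin{equation}\label{pi}
\int\zeta^m\,d\pi_z(\zeta)=\frac1\ell\sum_{u=b}^{b'-1}W_{u+m}(z)\overline{W_u(z)}\qquad(m\in\Z).
\end{equation}
In particular, $\pi_z$ depends continuously on $z$ in the weak topology.

Choose $z$ uniformly in $\T$, and then choose $\zeta$ according to $\pi_z$. For $m\ne0$, the right side of (\ref{pi}) has mean zero in $z$. Hence $\zeta$ is also uniformly distributed. Define
\[
H_0(\zeta)=\mathbb E\big[\,|f(z)|^2\,\big|\,\zeta\,\big],\qquad H(\zeta)=\tfrac12\big(H_0(\zeta)+H_0(\overline\zeta)\big).
\]
Then $0\le H\le N^2$, and (\ref{major}) follows from Jensen's inequality. By (\ref{pi}), $\widehat H(0)=N$ and
\begin{equation}\label{Hhat}
\widehat H(\pm m)=\frac1\ell\sum_{u=b}^{b'-1}\kappa\big(W_{u+m}\overline{W_u}\big)\qquad(m\ge1).
\end{equation}
This vanishes for large $m$, so $H$ is a trigonometric polynomial.

\emph{Step 2: the coefficients of $H$.} Assume now that $\ell>N/6$. Fix $b\le u<b'$. For $m\ge1$, let $x_m$ be the frequency of $W_{u+m}\overline{W_u}$, and write
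\[
\kappa_m=\kappa(W_{u+m}\overline{W_u}),\qquad\nu_m=\nu(x_m).
\]
Thus $|\kappa_m|\le\nu_m$. The $x_m$ are distinct, so (\ref{mass}) gives
\begin{equation}\label{mass2}
\sum_{m\ge1}\big(\nu_m-\widehat F(m)\big)\le0 .
\end{equation}

Let $1\le m<N$. If $u+m\le b'$, then $W_{u+m}\overline{W_u}=\Theta_{u,u+m}$, and we set $B(u,m)=2\eps(u,u+m)$. Otherwise $m=(b'-u)+j\ell+(v-b)$ for unique integers $0\le j\le5$ and $b<v\le b'$, and
\[
W_{u+m}\overline{W_u}=\Theta_{ub'}\,\Theta_{bb'}^{\,j}\,\Theta_{bv}.
\]
In this case we set $B(u,m)=7\big(\eps(u,b')+5\eps(b,b')+\eps(b,v)\big)$. In both cases Lemma \ref{product} gives
\begin{equation}\label{B}
\kappa_m+\nu_m\ge2\widehat F(m)-B(u,m)\qquad(1\le m<N).
\end{equation}

Let $B(u)=\sum_{1\le m<N}B(u,m)$. Since $\kappa_m\le\nu_m$, (\ref{B}) implies $\widehat F(m)-\nu_m\le\frac12B(u,m)$ for $m<N$. Combining this with (\ref{mass2}),
\[
\sum_{m\ge1}|\nu_m-\widehat F(m)|\le2\sum_{m\ge1}\big(\widehat F(m)-\nu_m\big)_+\le B(u).
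\]
Inequality (\ref{B}) also gives $0\le\nu_m-\kappa_m\le2(\nu_m-\widehat F(m))+B(u,m)$. The sum in (\ref{mass2}) remains nonpositive when restricted to $m<N$, so
\[
\sum_{1\le m<N}(\nu_m-\kappa_m)\le B(u).
\]
For $m\ge N$, we have $|\kappa_m-\widehat F(m)|=|\kappa_m|\le|\nu_m-\widehat F(m)|$. Altogether,
\[
\sum_{m\ge1}|\kappa_m-\widehat F(m)|\le2B(u).
\]
By (\ref{Hhat}), it follows that
\begin{equation}\label{HB}
\|H-F\|_\infty\le\frac4\ell\sum_{u=b}^{b'-1}B(u).
\end{equation}

\emph{Step 3: the choice of block.} Let $S=\sum_{u<v}\eps(u,v)=\delta(f)/2$. For fixed $u$, each $v$ arises in Step 2 from at most six values of $m$. Since $N/\ell<6$,
\begin{equation}\label{avg}
\frac1\ell\sum_{u=b}^{b'-1}B(u)\le\frac{12S}N+42\sum_{u<b'}\eps(u,b')+35N\eps(b,b')+42\sum_{v>b}\eps(b,v).
\end{equation}
Average over the integers $1\le b\le N-M$ and $M/2<\ell\le M$. There are at least $N/2$ choices of $b$ and at least $N/6$ choices of $\ell$, and each choice has $\ell>N/6$ and $b'\le N$.

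Each of the two sums on the right of (\ref{avg}) has average at most $2S/N$, and $\eps(b,b')$ has average at most $12S/N^2$. So for some block the right side of (\ref{avg}) is at most $600S/N$. With (\ref{HB}), this gives (\ref{close}).
\end{proof}

\begin{remark}
Step 1 also proves an averaged form of the whole conjecture. Take $b=1$ and $b'=N$. The sums $f_u=\sum_{j=0}^{N-1}W_{u+j}\in\mathcal P_N$, $1\le u<N$, are obtained from $f=f_1$ by cyclically permuting the ratios of consecutive terms. By (\ref{pi}),
\[
\frac1{N-1}\sum_u|f_u(z)|^2=\int F\,d\pi_z .
\]
By Jensen's inequality, the root mean square of the $f_u$ has $L^q$ norm at most $\|D_N\|_q$ for all $q\ge2$, and at least $\|D_N\|_q$ for all $0<q\le2$.
\end{remark}

\section{Proof of Theorem \ref{main}}\label{proof}

Let $N\ge3$ and $f\in\mathcal P_N$. Write $s=q/2=k+\eta$, where $k\ge2$ is an integer and $0\le\eta<1$. The functions $X=|f|^2/N^2$ and $Y=F/N^2$ take values in $[0,1]$. On that interval define
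\begin{gather*}
V(x)=\alpha x^k+\beta x^{k+1}-x^s,\\
\alpha=\frac{s(s-1)(1-\eta)}{k(k-1)},\qquad\beta=\frac{s(s-1)\eta}{k(k+1)}.
\end{gather*}
Then $\alpha\ge1-\eta$ and $\beta\ge\eta/3$. Also $V'(0)=0$ and
\[
V''(x)=s(s-1)x^{k-2}\big(1-\eta+\eta x-x^\eta\big).
\]
The last factor is the error in linear interpolation of the function $t\mapsto x^t$ between $t=0$ and $t=1$. That function has second derivative between $0$ and $\log^2x$, so
\begin{equation}\label{V2}
0\le V''(x)\le\tfrac12\eta(1-\eta)s^2x^{k-2}\log^2x .
\end{equation}
In particular, $V$ is convex and nondecreasing. By the definition of $V$,
\begin{equation}\label{identity}
\int(Y^s-X^s)=\alpha\int(Y^k-X^k)+\beta\int(Y^{k+1}-X^{k+1})-\int\big(V(Y)-V(X)\big).
\end{equation}
By Proposition \ref{gain}, the first two terms on the right have sum at least $ck^{-1/2}N^{-4}\delta(f)$.

For the last term, Proposition \ref{loss} and the convexity of $V$ give
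\begin{equation}\label{tangent}
\int\big(V(Y)-V(X)\big)\le\int\big(V(Y)-V(H/N^2)\big)\le1200\,\frac{\delta(f)}{N^3}\int V'(Y).
\end{equation}
By (\ref{dirichlet}), the set $\{Y>x\}$ has measure at most
\[
CN^{-1}\sqrt{(1-x)/x}\le CN^{-1}x^{-1/2}\log^{1/2}(1/x).
\]
Using (\ref{V2}), we find that
\begin{align*}
\int V'(Y)&=\int_0^1V''(x)\,|\{Y>x\}|\,dx\\
&\le\frac{C\eta(1-\eta)s^2}N\int_0^1x^{k-5/2}\log^{5/2}(1/x)\,dx\\
&=\frac{C\eta(1-\eta)s^2\,\Gamma(7/2)}{N(k-3/2)^{7/2}}\le\frac{C\eta(1-\eta)}{Nk^{3/2}} .
\end{align*}
Substituting these estimates in (\ref{identity}) gives
\[
\int(Y^s-X^s)\ge\Big(c-\frac{C\eta(1-\eta)}k\Big)k^{-1/2}N^{-4}\delta(f).
\]

Under (\ref{range}), we have $\eta(1-\eta)\le\operatorname{dist}(s,\Z)\le c_0s\le2c_0k$. So the factor in parentheses is at least $c/2$ if $c_0$ is small enough. By (\ref{moments}), $\int Y^s\le CN^{-1}k^{-1/2}$. Dividing, and decreasing $c_0$ if necessary, we obtain (\ref{stab}).

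By (\ref{stab}) and Lemma \ref{local}, every $f\in\mathcal P_N$ satisfies (\ref{HL}), and strictly so unless $f\in\mathfrak D_N$. Members of $\mathfrak D_N$ give equality, since their moduli are equimeasurable with $|D_N|$. Finally, a sum (\ref{sum}) with some $|a_j|<1$ is a nontrivial convex combination of distinct elements of $\mathcal P_N$. For such a sum (\ref{HL}) is strict, by the strict convexity of $L^q$. \qed

\subsection{Optimality of the power of $\delta(f)$}\label{opt}

\begin{lemma}
For all $q\ge4$ and $f\in\mathcal P_N$,
\[
\|f\|_q^q\ge\Big(1-Cq\,\frac{\delta(f)}{N^3}\Big)\|D_N\|_q^q .
\]
\end{lemma}

\begin{proof}
We may assume $N\ge3$. Apply (\ref{tangent}) with $V(x)=x^s$, $s=q/2$. By (\ref{moments}), $\int V'(Y)=s\int Y^{s-1}\le Cs\int Y^s$.
\end{proof}

For each $N\ge3$, the deficit $\delta(f)$ takes arbitrarily small positive values on $\mathcal P_N$, as one sees by slightly rotating one coefficient of $D_N$. Hence $\delta(f)/N^3$ cannot be replaced by a smaller power of itself in (\ref{stab}).

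\section{The constrained problem on $\R$}\label{real}

\begin{proof}[Proof of Corollary \ref{line}]
First let $f$ be any sum (\ref{sum}). Replace the $a_j$ by independent unimodular random variables with means $a_j$, to obtain a random $f'\in\mathcal P_N$. By Jensen's inequality, $\|f\|_q^q\le\mathbb E\|f'\|_q^q$.

The equation $n_i+n_j=n_k+n_l$ has only $O(N^2)$ solutions with a repeated index, so $\mathbb E\|f'\|_4^4\le\|f\|_4^4+CN^2$. Averaging (\ref{stab}) therefore gives
\begin{equation}\label{disc}
\|f\|_q^q\le\Big(1-c_0\frac{\|D_N\|_4^4-\|f\|_4^4}{N^3}+\frac CN\Big)\|D_N\|_q^q .
\end{equation}

Since $|g|\le1_E$ and $|E|=1$, there are step functions
\[
g_N=\sum_{j=1}^Na_j1_{[n_j/N,\,(n_j+1)/N)},\qquad n_1<\cdots<n_N,\quad|a_j|\le1,
\]
with $a_j$ and $n_j$ depending on $N$, which converge to $g$ in $L^1$. Being uniformly bounded, they also converge in $L^p$ for $1\le p\le2$.

Let $f_N$ be the corresponding sum (\ref{sum}), and use the convention $\widehat g(\xi)=\int e^{-2\pi ix\xi}g(x)\,dx$. For $r\ge2$,
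\[
N^{1-r}\|f_N\|_r^r=\int_{|\xi|\le N/2}|\widehat{g_N}(\xi)|^r\Big(\frac{\pi\xi/N}{\sin(\pi\xi/N)}\Big)^rd\xi .
\]
By the Hausdorff--Young inequality, $\widehat{g_N}\to\widehat g$ in $L^r$. The second factor is bounded on the domain of integration and tends to $1$ pointwise. Hence $N^{1-r}\|f_N\|_r^r\to\|\widehat g\|_r^r$. In the same way, $N^{1-r}\|D_N\|_r^r\to\|\widehat{1_I}\|_r^r$.

Apply (\ref{disc}) to $f_N$, multiply by $N^{1-q}$, and let $N\to\infty$, using these limits for $r=4$ and $r=q$.
\end{proof}

\end{document}
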